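\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\wt}{\widetilde}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Top}{\mathsf{top}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}

\title{Randomized Convex Optimization with Limited Memory:\\ A Sharp Threshold and a Subpolynomial Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study randomized first-order algorithms that minimize a $1$-Lipschitz convex function on the $d$-dimensional unit ball to accuracy $\eps\le d^{-5}$. We prove that $\wt\Omega(d^{5/4+\delta/8})$ queries are necessary with $d^{2-\delta}$ bits of memory, and that $\wt\Omega(d^{5/4})$ queries remain necessary with $c\,d^2\log(1/\eps)$ bits, for an absolute constant $c>0$. At polynomial accuracy, saving a large constant factor on the memory of cutting-plane methods therefore costs a polynomial factor in queries.

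We also show that no such tradeoff can be polynomial in $1/\eps$. With $\ell=\log(d/\eps)$, we give an algorithm that uses $O(d\ell^2)$ bits and $\exp(O(\sqrt{\ell\log(d\ell)}))$ queries. Thus, up to a logarithmic factor in memory, gradient descent is not Pareto-optimal for convex optimization.
\end{abstract}

\section{Introduction}

Let $F$ be a convex, $1$-Lipschitz function on the unit ball $\B\subseteq\R^d$. A first-order oracle answers a query $x\in\B$ with the value $F(x)$ and a subgradient at $x$. The task is to find an $\eps$-optimal point, that is, a point $x\in\B$ with $F(x)\le\min_\B F+\eps$. Two classical families of methods solve this problem \cite{NY83}. Gradient descent stores $O(d\log(1/\eps))$ bits and asks $O(1/\eps^2)$ queries. For $\eps\le1/\sqrt d$, cutting-plane methods ask the optimal $O(d\log(1/\eps))$ queries and can be run with $O(d^2\log(1/\eps))$ bits \cite{BZJ23b}. Woodworth and Srebro \cite{WS19} asked which other combinations of memory and queries are possible.

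Marsden, Sharan, Sidford and Valiant \cite{MSSV22} proved the first tradeoff. Blanchard, Zhang and Jaillet \cite{BZJ23a} then showed that deterministic algorithms with $d^{2-\delta}$ bits need $\wt\Omega(d^{1+\delta/3})$ queries. Chen and Peng \cite{CP23}, whose paper is our starting point, obtained the bound $d^{1+\delta/6-o(1)}$ for randomized algorithms at accuracy $\exp(-\log^5d)$. The strongest bounds we know of are in a recent preprint of Menart, Nikolov and Shamir \cite{MNS26}. At polynomial accuracy, they give $\wt\Omega(d^{1+\delta/2})$ for randomized algorithms and $\wt\Omega(\min\{d^{8/5},d^{4/3+2\delta/3}\})$ for deterministic ones.

\subsection{Our Contribution}

All of these randomized bounds fall to the trivial order $d$ as $\delta\to0$. They leave open that a randomized algorithm could save a polylogarithmic factor in memory at a polylogarithmic price in queries. Our main theorem rules this out, even when the saving is only a constant factor.

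\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $d$ be sufficiently large, $\eps\le d^{-5}$, and $d\log(1/\eps)\le S\le c\,d^2\log(1/\eps)$. Every randomized $S$-bit algorithm that finds an $\eps$-optimal point with probability at least $2/3$ makes at least
\[
c\cdot\frac{d^{5/4}}{\log^{1/4}d}\cdot\left(\frac{d^2\log(1/\eps)}{S}\right)^{1/8}
\]
queries. In particular, for $\delta\in(0,1)$, memory $d^{2-\delta}$ forces $\wt\Omega(d^{5/4+\delta/8})$ queries.
\end{theorem}

For $\eps=d^{-C}$ with $C\ge5$, the memory required for $\wt O(d)$ queries is thus $\Theta(d^2\log(1/\eps))$, with no logarithmic slack. Theorem~\ref{thm:main} improves on \cite{MSSV22,BZJ23a,CP23} for every $\delta\in(0,1)$, and on the randomized bound of \cite{MNS26} for $\delta<2/3$.

The proof consists of a reduction to a game and a lower bound for that game. If the game bound of \cite{MNS26} is used in place of ours, the reduction improves their randomized bound for every $\delta\in(0,1)$.

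\begin{theorem}[Conditional]\label{thm:cond}
Assume the marked subspace proposition of \cite{MNS26}, restated as Proposition~\ref{prop:mns}. Then for $\eps\le d^{-7}$ and $\delta\in(0,1)$, randomized algorithms with $d^{2-\delta}$ bits need $\wt\Omega(d^{5/4+\delta/4})$ queries.
\end{theorem}

Section~\ref{sec:compare} explains why we state this as conditional. Our other results do not use that proposition.

How far can such lower bounds go? For the feasibility problem, Blanchard \cite{Bla24} proved that nearly linear memory forces about $1/\eps^2$ queries, and expressed the hope of extending his techniques to optimization. The natural goal is a bound of $\eps^{-\Omega(1)}$ queries for all algorithms with subquadratic memory. We disprove this, already for nearly linear memory.

\begin{theorem}\label{thm:alg}
Let $d\ge2$, $\eps\le1/2$ and $\ell=\log(d/\eps)$. There is a randomized algorithm that finds an $\eps$-optimal point with probability at least $2/3$, using $O(d\ell^2)$ bits of memory and
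\[
\exp\Big(O\big(\sqrt{\ell\log(d\ell)}\big)\Big)
\]
queries. For every $\alpha\in(0,1]$, this is at most $\eps^{-\alpha}(d\ell)^{O(1/\alpha)}$.
\end{theorem}

The algorithm is polynomially faster than gradient descent once $\eps\le d^{-C}$ for a large constant $C$. At the accuracy $\eps=\exp(-\log^5d)$ of \cite{CP23}, it uses $d\poly(\log d)$ bits and $\exp(O(\log^3d))=\eps^{-o(1)}$ queries.

We do not determine the whole tradeoff, and we do not improve the deterministic bound of \cite{MNS26}. It remains open whether subquadratic memory allows $\poly(d,\log(1/\eps))$ queries.

\subsection{Additional related work}

\paragraph{Feasibility problems} The lower bounds of Blanchard \cite{Bla24} and of Yu and Blanchard \cite{YB26} use separation oracles whose answers change with time. Our algorithm relies on asking the same query many times and getting the same answer, so it does not conflict with them.

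\paragraph{Algorithms with small memory} The recursive cutting-plane method of \cite{BZJ23b} uses $O(d\log(1/\eps))$ bits and $O(\log(1/\eps))^d$ queries. It beats gradient descent only when $\eps$ is exponentially small in $d$. Two of our subroutines follow known ideas: computing gradients by finite differences at random points \cite{LSV18}, and solving linear systems in linear space by modular arithmetic \cite{LNY25}.

\section{Technique overview}

\subsection{Reduction to the correlated query game}

We use a variant of the correlated orthogonal vector game of \cite{CP23}. As in \cite{MNS26}, rows are obtained by queries and the required correlation scales with the length of the query.

Throughout, $A$ has $m=\lceil d/2\rceil$ independent rows $a_1,\dots,a_m$, each uniform on the unit sphere of $\R^d$. Let $\Top_A(x)$ be the first vector in the list $a_1,-a_1,a_2,-a_2,\dots$ whose inner product with $x$ equals $\|Ax\|_\infty$.

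\begin{definition}[Correlated query game]\label{def:game}
The $(S,n,\theta,\xi)$-game is played on a fixed subspace $E\subseteq\R^d$. Alice sees $A$ and sends Bob $S$ bits. Bob also receives a uniformly random unit vector $v\in E$, independent of $A$. He makes $n$ adaptive queries $x\in\B$, each answered by $\Top_A(x)$. He wins if one of his queries satisfies
\[
\|Ax\|_\infty\le\xi\qquad\text{and}\qquad|\ip vx|\ge\theta\|\proj_E x\|+1/d.
\]
The game is \emph{hard} if, whenever $\dim E\ge d/4$, every deterministic protocol wins with probability at most $1/d$.
\end{definition}

The hard function is a maximum of three terms. A matrix term \cite{MSSV22} hides everything away from $\ker A$. A Nemirovski chain $\max_{j\le N}(\ip{v_j}x-j\gamma)$, with $\gamma\approx N^{-3/2}$, reveals its vectors one at a time \cite{Nem94}. A wall, an idea of Bubeck, Jiang, Lee, Li and Sidford \cite{BJLLS19}, keeps useful queries within distance $r$ of the span of the known vectors. To pass $v_i$, the algorithm must win the game with $\theta\approx\gamma/r$.

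The key point is that two different correlations are involved. The algorithm can reach correlation $\theta$ with the current vector, which it has seen. With later vectors it gets only the chance correlation $\mu\approx d^{-1/2}$. The wall has to conceal only the later vectors, so we build it at scale $\mu$. This gives $r=\mu\sqrt N$ and hence $N\approx(\theta\mu)^{-1/2}$. There are about $d^{1/4}$ stages even when $\theta$ is a constant.

\subsection{Lower bound for the correlated query game}

Let $\theta\approx\sqrt{s/d}$. Bob's answers miss a random set of $s$ rows with probability at least $2^{-s}$. An event of this probability is too large to confine $v$ near any subspace of dimension below $s$. We can therefore collect $s$ robustly independent winning queries, all computed without those rows. They satisfy $s^2$ constraints of precision $\xi$ that involve the missing rows. Only Alice's message can account for this, so $S=\Omega(s^2\log(1/\xi))$.

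\subsection{An algorithm with nearly linear memory}

A cutting-plane method stores a change of coordinates that makes a sublevel set round. We store instructions for recomputing one from the oracle.

The main lemma finds a \emph{single} point such that the gradients in a Gaussian cloud around it identify all long directions of the set, up to an aspect ratio $1/\tau$. This point comes from minimizing a randomly tilted smoothing of the set's gauge. A search of cost $\poly(1/\tau)$ selects $\wt O(d)$ useful points of the cloud, and we keep only their indices. With these, the change of coordinates can be applied using $\poly(d,\ell)$ queries.

Nesting the construction $H\approx\ell/\log(1/\tau)$ times costs $\poly(1/\tau)\cdot(d\ell)^{O(H)}$ queries. The search cost is not raised to the power $H$, because its outcome is stored. Balancing the two factors gives Theorem~\ref{thm:alg}.

\subsection{Comparison with \cite{CP23,MNS26}}\label{sec:compare}

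From a game with threshold $\theta$, the reduction of \cite{CP23} obtains about $\theta^{-2/3}$ stages. The reduction of \cite{MNS26}, which introduced walls to this problem, obtains about $\theta^{-1}$. Both quantities are constant when $\theta$ is.

Our game bound has the same threshold $s\approx\sqrt S$ as that of \cite{CP23}, and the idea of deleting rows comes from there. The way we delete them is the cell sampling method of \cite{PTW10}. We need no iterated encoding, because deleting rows that $\Top_A$ never returns leaves Bob's run unchanged. This is what gives polynomial accuracy and the exact order of the memory threshold.

The marked subspace proposition of \cite{MNS26} gives the better threshold $s\approx S/d$. Its proof uses a lemma stating that $t$ row queries raise certain posterior probabilities about the unread rows by a factor of at most $d^{O(t)}$. We could not confirm this step for messages that become informative only after a row is read, such as a kernel vector encrypted with that row. For this reason we prove our own game bound and keep Theorem~\ref{thm:cond} separate.

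\section{Preliminaries}

\paragraph{Notation} We write $\|\cdot\|$ for the Euclidean or operator norm, $\proj_E$ for orthogonal projection onto $E$, and $\log$ for the binary logarithm. Tildes on $O$ and $\Omega$ hide logarithmic factors. In Sections~\ref{sec:reduction} and~\ref{sec:game}, $d$ is sufficiently large.

We work in the model of \cite{CP23}.

\begin{definition}[Memory-constrained algorithm]
A deterministic $S$-bit algorithm has a state in $\{0,1\}^S$. Each query, and the final output, is a function of the current state. The next state is an arbitrary measurable function of the current state and the oracle's answer. A randomized algorithm is a probability distribution on deterministic ones.
\end{definition}

In particular, a randomized algorithm may consult a fixed sequence of independent Gaussian vectors, and it needs to store only an index to read one of them again.

\section{Reduction to the correlated query game}\label{sec:reduction}

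Put $\mu=8\sqrt{\ln d/d}$. This section proves the following lemma.

\begin{lemma}[Reduction]\label{lem:reduction}
Let $\mu\le\theta\le1/4$, $\xi\le1/d$ and $n\le d$, and suppose that the $(S,n,\theta,\xi)$-game is hard. Then every randomized $S$-bit algorithm that finds a $(\xi/d)$-optimal point with probability at least $2/3$ makes at least $nN$ queries, where $N=\lfloor(240\,\theta\mu)^{-1/2}\rfloor$.
\end{lemma}

Set $\gamma=1/(60N^{3/2})$ and $r=\mu\sqrt N$. We have $1\le N\le\sqrt d$ and
\begin{equation}\label{eq:param}
\mu r\le\theta r\le\gamma/4,\qquad 1/d\le\gamma/8,\qquad \xi\le r.
\end{equation}

\paragraph{Hard instance} Let $E_0$ be the span of the first $\lfloor d/3\rfloor$ coordinates. Let $v_1,\dots,v_N$ be a uniformly random orthonormal sequence in $E_0$, independent of $A$. Put $E_i=E_0\cap\{v_1,\dots,v_i\}^\perp$, so that $\dim E_i\ge d/4$. Define the walls
\[
w_i(x)=\max_{y\in Y_i}\ip yx,\qquad Y_i=\{y\in E_0\cap\B:\ |\ip{v_j}y|\le\mu\text{ for all }j\le i\},
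\]
and let $y_i(x)$ be the unique maximizer of least norm. Since $Y_i\supseteq E_i\cap\B$, we have $w_i(x)\ge\|\proj_{E_i}x\|$. For $1\le i\le N$, let
\begin{equation}\label{eq:F}
F_i(x)=\frac\xi2\max\left\{\frac2\xi\|Ax\|_\infty-1,\ \ \frac2r\,w_i(x)-1,\ \ \max_{j\le i}\big(\ip{v_j}x-j\gamma\big)\right\}.
\end{equation}
Each $F_i$ is convex and $1$-Lipschitz, and depends only on $A,v_1,\dots,v_i$. The hard instance is $F=F_N$.

\paragraph{First-order oracle} The oracle of $F_i$ finds the first term of \eqref{eq:F} that attains the maximum, with the chain terms ordered by $j$. It returns the corresponding subgradient $\Top_A(x)$, $(\xi/r)y_i(x)$ or $(\xi/2)v_j$.

We first bound the optimal value.

\begin{lemma}\label{lem:opt}
With probability $1-e^{-\Omega(d)}$, we have $\min_\B F\le-2N\gamma\xi$.
\end{lemma}

\begin{proof}
Generate $A$ by normalizing the rows of a standard Gaussian matrix $[A_1\ A_2]$, where $A_1$ holds the first $\lfloor d/3\rfloor$ columns. By Lemma~\ref{lem:sv}, with probability $1-e^{-\Omega(d)}$, we have $\|A_1\|\le1.3\sqrt d$ and all $m$ singular values of $A_2$ are at least $0.1\sqrt d$.

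Take $u=-\frac1{15\sqrt N}\sum_jv_j$ and $x=(u,-A_2^+A_1u)$, where $A_2^+$ is the pseudoinverse. Then $Ax=0$ and $\|x\|\le14\|u\|\le1$. The matrix term at $x$ equals $-1$. Since $w_N(x)\le\mu\sqrt N/15=r/15$, the wall term is at most $-13/15$. Every chain term is at most $-1/(15\sqrt N)=-4N\gamma$. Hence $F(x)\le-2N\gamma\xi$.
\end{proof}

Fix a deterministic $S$-bit algorithm that makes fewer than $nN$ queries. Treat its output as one more query, and repeat that query until there are exactly $nN$.

\begin{definition}[Staged run]
Divide the queries into $N$ consecutive stages of length $n$. In the \emph{staged run}, the queries of stage $i$ are answered by the oracle of $F_i$. A query $x$ of stage $i$ is \emph{typical} if
\begin{enumerate}
\item it does not meet the winning condition of Definition~\ref{def:game} for $E=E_{i-1}$ and $v=v_i$; and
\item for every $j>i$, we have $|\ip{v_j}x|\le\mu\|\proj_{E_i}x\|$ and $|\ip{v_j}{y_i(x)}|\le\mu$.
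\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:typical}
With probability $1-o(1)$, all queries of the staged run are typical.
\end{lemma}

\begin{proof}
Fix $i$ and condition on $v_1,\dots,v_{i-1}$. The state at the start of stage $i$ is then a function of $A$, and we use it as Alice's message. The vector $v_i$ is uniform on the unit sphere of $E_{i-1}$ and independent of $A$. Bob knows $v_1,\dots,v_i$, so he can compute the answer of the oracle of $F_i$ at $x$ from $\Top_A(x)$. Stage $i$ is therefore a play of the game, and the first condition fails in it with probability at most $1/d$.

Next, condition on $A,v_1,\dots,v_i$. This determines every query $x$ of stage $i$, as well as $y_i(x)$. Each $v_j$ with $j>i$ is uniform on the unit sphere of $E_i$. By Lemma~\ref{lem:sphere} with $t=\ln d$, each inequality in the second condition fails with probability at most $d^{-4}$.

The total failure probability is at most $N/d+2nN^2d^{-4}=o(1)$.
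\end{proof}

\begin{lemma}\label{lem:agree}
At a typical query $x$ of stage $i$, the oracles of $F_i$ and $F$ give the same answer, and $F(x)>-N\gamma\xi$.
\end{lemma}

\begin{proof}
By the second condition, $y_i(x)\in Y_N$. Since $Y_N\subseteq Y_i$, this gives $w_N(x)=w_i(x)$ and $y_N(x)=y_i(x)$. It remains to show that the maximum in \eqref{eq:F} is strictly larger than $-2N\gamma$ and than every chain term with $j>i$.

If $\|Ax\|_\infty>\xi$ or $\|\proj_{E_i}x\|>r$, the maximum exceeds $1$. All chain terms are below $1$, so we are done.

Otherwise, let $h=|\ip{v_i}x|$. If $h\ge\gamma/2$, then \eqref{eq:param} gives
\[
\theta\|\proj_{E_{i-1}}x\|+\frac1d\le\theta h+\theta r+\frac1d\le\frac h4+\frac{3\gamma}8\le h,
\]
which contradicts the first condition. So $h<\gamma/2$, and the $i$-th chain term exceeds $-(i+\frac12)\gamma\ge-2N\gamma$. Every chain term with $j>i$ is at most $\mu r-(i+1)\gamma\le-(i+\frac34)\gamma$.
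\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Suppose that the events of Lemmas~\ref{lem:opt} and~\ref{lem:typical} hold. By Lemma~\ref{lem:agree} and induction on time, the run on $F$ coincides with the staged run. Its output has error more than $N\gamma\xi=\xi/(60\sqrt N)>\xi/d$. So every deterministic algorithm with fewer than $nN$ queries succeeds on the random instance with probability $o(1)$. Averaging extends this to randomized algorithms.
\end{proof}

\section{Lower bound for the correlated query game}\label{sec:game}

\begin{theorem}[Hardness of the game]\label{thm:game}
Let $s$ be an integer with $\sqrt d\le s\le d/4$. Let $\theta=8\sqrt{s/d}$, $n\le d/8$, $\xi\le d^{-4}$ and $S\le\frac14s^2\log(1/\xi)$. Then the $(S,n,\theta,\xi)$-game is hard.
\end{theorem}

We need two lemmas. The first says that winning queries are far from any small subspace chosen before $v$.

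\begin{lemma}\label{lem:escape}
Let $U\subseteq\R^d$ be a fixed subspace of dimension at most $s$, and let $\theta=8\sqrt{s/d}$. With probability at least $1-e^{-4s}$ over $v$, every $x$ with $|\ip vx|\ge\theta\|\proj_Ex\|+1/d$ satisfies $\dist(x,U)\ge1/d$.
\end{lemma}

\begin{proof}
Let $U'=\proj_EU$. By Lemma~\ref{lem:sphere}, $\|\proj_{U'}v\|\le\theta$ with the stated probability. In that case, writing $x'=\proj_Ex$, we get
\[
|\ip vx|=|\ip v{x'}|\le\theta\|x'\|+\dist(x',U')\le\theta\|x'\|+\dist(x,U).\qedhere
\]
\end{proof}

Following \cite{MSSV22,CP23}, call $x_1,\dots,x_s$ \emph{robustly independent} if each $x_j$ is at distance at least $1/d$ from the span of its predecessors.

\begin{lemma}\label{lem:small}
Let $x_1,\dots,x_s$ be robustly independent, let $\xi\le d^{-4}$, and let $a$ be a uniformly random unit vector. Then $\Pr[\,|\ip a{x_j}|\le\xi\text{ for all }j\,]\le\xi^{s/2}$.
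\end{lemma}

\begin{proof}
Write $a=g/\|g\|$ with $g$ standard Gaussian. The length $\|g\|$ is independent of $a$ and is at most $\sqrt{2d}$ with probability at least $1/2$. So the probability in question is at most $2\Pr[\,|\ip g{x_j}|\le\sqrt{2d}\,\xi\text{ for all }j\,]$. Given the earlier inner products, $\ip g{x_j}$ is Gaussian with standard deviation at least $1/d$. This gives the bound $2(\sqrt2\,d^{3/2}\xi)^s\le(d^2\xi)^s\le\xi^{s/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
Suppose that a protocol wins with probability more than $1/d$. Put $\beta=4^{-s}$.

\emph{Deleting rows.} In any play, Bob's answers come from at most $n$ rows. A uniformly random set $Q$ of $s$ row indices misses them with probability at least $(1-\frac n{m-s})^s\ge2^{-s}$. Call a win \emph{clean} if no answer comes from a row in $Q$. By averaging, we can fix $Q$ so that a clean win has probability at least $2^{-s}/d\ge4\beta$. Call $A$ \emph{good} if a clean win has probability at least $2\beta$ over $v$. Then $A$ is good with probability at least $2\beta$.

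\emph{Repeating the game.} Draw one matrix $A$ and independent vectors $v^1,\dots,v^s$, and play once with each vector. Let $\mathcal E$ be the event that all $s$ plays are clean wins and that their first winning queries $x_1,\dots,x_s$ are robustly independent.

Fix a good $A$ and the first $j-1$ plays, all of them clean wins. Apply Lemma~\ref{lem:escape} to the span of $x_1,\dots,x_{j-1}$. With probability at least $2\beta-e^{-4s}\ge\beta$, play $j$ is a clean win and $x_j$ is at distance at least $1/d$ from that span. Therefore
\begin{equation}\label{eq:low}
\Pr[\mathcal E]\ge\beta^{s+1}\ge2^{-3s^2}.
\end{equation}

\emph{Counting messages.} Fix a string $M\in\{0,1\}^S$ and times $t_1,\dots,t_s\le n$. Let $\wt x_j$ be Bob's $t_j$-th query when he receives $M$ and $v^j$, and his queries are answered from $A$ with the rows in $Q$ deleted. These vectors are independent of the rows in $Q$. By Lemma~\ref{lem:small}, the probability that they are robustly independent and satisfy $|\ip{a_q}{\wt x_j}|\le\xi$ for all $q\in Q$ and all $j$ is at most $\xi^{s^2/2}$.

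Deleting the rows in $Q$ changes no answer in a clean win. So if $\mathcal E$ holds, the event just described holds for Alice's actual message and the actual winning times. A union bound gives
\begin{equation}\label{eq:up}
\Pr[\mathcal E]\le2^Sn^s\xi^{s^2/2}\le2^{s^2}\xi^{s^2/4}\le(2/d)^{s^2}.
\end{equation}
For $d>16$, this contradicts \eqref{eq:low}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\xi=\eps^{4/5}$, $s=\lceil\sqrt{5S/\log(1/\eps)}\,\rceil$, $\theta=8\sqrt{s/d}$ and $n=\lfloor d/8\rfloor$. Then $\xi\le d^{-4}$, $\eps\le\xi/d$ and $S\le\frac14s^2\log(1/\xi)$. For small $c$ we also have $\sqrt d\le s\le d/1024$, so $\mu\le\theta\le1/4$. By Theorem~\ref{thm:game} and Lemma~\ref{lem:reduction}, the number of queries is at least
\[
nN=\Omega\big(d^{3/2}(s\log d)^{-1/4}\big).
\]
Substituting the value of $s$ gives the theorem.
\end{proof}

We turn to Theorem~\ref{thm:cond}. Its hypothesis is the following statement from \cite[Section 3]{MNS26}, specialized to unit rows, no hint and no offsets. A row query at $x$ returns a row that maximizes $\ip{a_j}x$.

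\begin{proposition}[Marked subspace, \cite{MNS26}]\label{prop:mns}
There is a constant $C_1$ with the following property. Let $S\le d^2/(64\log d)$ and $k\ge32\max\{S/d,\log d\}$. For every map from matrices to $S$-bit messages, one can choose subspaces $U(A)$ of dimension at most $k$ such that the following holds. Any randomized player who receives the message and makes fewer than $d/(C_1\log d)$ row queries has probability $O(d^{-3})$ of querying a point $x$ with
\[
\|Ax\|_\infty\le\tfrac12d^{-4.5}\|x\|\qquad\text{and}\qquad\dist(x,U(A))>d^{-1.5}\|x\|.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
Take $k=\lceil32d^{1-\delta}\rceil$, $\theta=8\sqrt{k/d}$ and $\xi=d^{-6}$. Regard $v$ as Bob's private randomness, and simulate $\Top_A(x)$ by row queries at $x$ and $-x$. A winning query has $1/d\le\|x\|\le1$, so it meets the first condition of Proposition~\ref{prop:mns}. By Lemma~\ref{lem:escape}, it meets the second one too, except with probability $e^{-4k}$. So the game is hard for some $n=\Omega(d/\log d)$. Lemma~\ref{lem:reduction} now gives $\wt\Omega(d^{3/2}k^{-1/4})=\wt\Omega(d^{5/4+\delta/4})$ queries.
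\end{proof}

\section{An algorithm with nearly linear memory}

We now prove Theorem~\ref{thm:alg}. We may assume that $\eps$ is a power of two.

\paragraph{Parameters} For a large absolute constant $C$, let
\[
\tau=2^{-\lceil C\sqrt{\ell\log(d\ell)}\rceil},\qquad\sigma=\tau^{16},\qquad\zeta=\sigma^{10}.
\]
Since $\log(d\ell)\le2\ell$, we have $\log(1/\tau)=O(\ell)$ and $\tau\le(d\ell)^{-C/2}$. The latter lets us bound any fixed polynomial in $d$ and $\ell$ by $1/\tau$.

\begin{definition}[Round body, evaluator]
A compact convex set $K$ is \emph{$R$-round} if $\B\subseteq K\subseteq R\B$. Its gauge is $\phi(x)=\inf\{t>0:x\in tK\}$. An \emph{evaluator} for $K$ is a deterministic subroutine which, at precision $B$, takes a vector $x\in(2^{-B}\mathbb Z)^d$ with $\|x\|_\infty\le2^B$ and returns $\phi(x)$ to within $2^{-B}$.
\end{definition}

The gauge of a round body is nonnegative, sublinear and $1$-Lipschitz. Each of its subgradients $g$ satisfies $\ip gy\le\phi(y)$ for all $y$. The main step of the algorithm makes a body rounder, at a cost that does not depend on $R$.

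\begin{lemma}[Dilation]\label{lem:dilate}
Suppose we have an evaluator for an $R$-round body $K$. With $\tau^{-O(1)}$ calls at precision $O(\log(1/\tau))$ and with $O(d\log^2(1/\tau))$ bits of memory, one can compute a record with the following properties, with probability $1-O(\tau)$. Together with the evaluator, it determines a vector $c$ and a symmetric positive definite matrix $P$, with $\|c\|,\|P\|,\|P^{-1}\|\le\tau^{-O(1)}$, such that:
\begin{enumerate}
\item The body $K'=P^{-1}(K-c)$ is $(\tau R+\sigma^{-9})$-round.
\item At any precision $B\ge\log(1/\tau)$, one can multiply by $P$ and run an evaluator for $K'$. Each operation takes $O(dB)$ further bits and $\poly(d,B)$ calls to the evaluator for $K$, at precision at most $B+O(\log(1/\tau))$.
\end{enumerate}
\end{lemma}

\subsection{Smoothing}

Let $z$ be a standard Gaussian vector and put $f(x)=\E\phi(x+z)$. Then $f$ is smooth and convex, $\phi\le f\le\phi+\sqrt d$, and $\nabla f(x)=\E\nabla\phi(x+z)$. Gaussian integration by parts and Cauchy--Schwarz give
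\begin{equation}\label{eq:hess}
y^\top\nabla^2f(x)\,y=\E\big[\ip{\nabla\phi(x+z)}y\ip zy\big]\le\|y\|\,\big(\E\ip{\nabla\phi(x+z)}y^2\big)^{1/2}.
\end{equation}
In particular, $\nabla^2f\preceq I$.

Let $t=\zeta^4$. By rounding $x$ and calling the evaluator at a fixed precision, we obtain a multiple $\wt\phi(x)$ of $t^3$ that is within $t^2$ of $\phi(x)$. Define $\hat g(x)$ to have coordinates $(\wt\phi(x+te_i)-\wt\phi(x))/t$. This is a deterministic function of $x$, and its coordinates lie in $[-2,2]$.

By convexity, the exact difference quotient of $\phi$ is at least $\partial_i\phi$. At $x+z$, its expected excess is $(f(x+te_i)-f(x))/t-\partial_if(x)\le t/2$. Hence, for every $x$,
\begin{equation}\label{eq:fd}
\E\|\hat g(x+z)-\nabla\phi(x+z)\|\le3d\zeta^4.
\end{equation}

The origin may be far from the center of $K$, so we measure a vector by writing it as a difference of two points. Define
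\begin{align*}
\|u\|_K&=\min\{\phi(a)+\phi(b)+\zeta\|a\|+\zeta\|b\|:\ a-b=u\},\\
\Psi(u,b)&=f(b+u)+f(b)+\tfrac12\zeta^2\|b\|^2.
\end{align*}
The first is a norm with $\|u\|_K\le(1+\zeta)\|u\|$. By John's theorem, there is a symmetric positive definite matrix $J$, used only in the analysis, such that
\[
\|u\|_K\le\|Ju\|\le\sqrt d\,\|u\|_K\qquad\text{for all }u.
\]

\subsection{Computing one dilation}

The procedure of Lemma~\ref{lem:dilate} has four steps.
\begin{enumerate}
\item Draw a standard Gaussian vector $p$. Let $(u_p,b_p)$ minimize $\Psi(u,b)+\frac12\|\tau^8u-p\|^2$, and put $a=b_p+u_p$. Compute $\hat a$ with $\|\hat a-a\|\le\zeta$.
\item Draw standard Gaussian vectors $z_i$ for $i\le\sigma^{-5}$, and let $\hat g_i=\hat g(\hat a+z_i)$. Start with $W=\sigma^2I$ and scan the indices in order. Whenever $\det(W+\hat g_i\hat g_i^\top)>2\det W$, \emph{select} $i$ and add $\hat g_i\hat g_i^\top$ to $W$.
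\item For the final $W$, let $\Pi=\sigma^2W^{-1}$, $P_0=I+\tau^{-2}\Pi$ and $q_i=P_0e_i$. For each $i\le d$, compute a point $b_i$ within $\zeta$ of the minimizer of $\Psi(q_i,\cdot)$. Accumulate a vector $c_0$ within distance $1$ of $\sum_i(b_i+q_i/2)$.
\item Set $c=c_0/(10d^2)$ and $P=P_0/(20d^2)$. The record consists of $\hat a$, $c_0$ and the selected indices.
\end{enumerate}

\paragraph{Implementation} The objectives in Steps 1 and 3 are $\zeta^2$-strongly convex and $4$-smooth. On the events considered below, their minimizers have norm $\tau^{-O(1)}$. A gradient step of size $1/4$ contracts the distance to the minimizer by a factor $1-\zeta^2/4$. So $\tau^{-O(1)}$ steps, each with error at most $\zeta^3/16$, reach distance $\zeta/2$. By \eqref{eq:fd} and Hoeffding's inequality, averaging $\tau^{-O(1)}$ fresh samples of $\hat g$ per step gives this accuracy, with total failure probability $O(\tau)$. Only $O(1)$ vectors with $O(\log(1/\tau))$ bits per entry are stored.

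If Step 2 selects $k$ indices, then $2^k\le\det(W/\sigma^2)\le(1+4dk/\sigma^2)^d$. Hence $k=O(d\log(1/\tau))$, and the record has $O(d\log^2(1/\tau))$ bits.

The matrix $W$ is never stored. Each entry is a dyadic rational with $O(\log(1/\tau))$ bits, and it can be recomputed exactly from the record with $O(k)$ calls to the evaluator. Lemma~\ref{lem:det} then provides the determinants in Step 2 and all products with $P_0$ or $P$.

\subsection{Analysis}

The first lemma shows that the curvature at the single point $a$ controls $\|\cdot\|_K$ in every direction. It also shows that the gradients near $a$ are bounded from both sides in terms of this norm.

\begin{lemma}[One point suffices]\label{lem:point}
With probability at least $1-2\tau$ over $p$, we have $\|u_p\|,\|b_p\|\le\tau^{-O(1)}$ and, for all $y\in\R^d$,
\begin{align}
\|y\|_K^2&\le\tau^{-10}\big(y^\top\nabla^2f(a)\,y+\sigma\|y\|^2\big),\label{eq:curv}\\
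\E_z|\ip{\nabla\phi(a+z)}y|&\le\tau^{-1}\|y\|_K.\label{eq:two}
\end{align}
\end{lemma}

\begin{proof}
Let $D=2\sqrt d+\|p\|^2/2$. The objective of Step 1 is a sum of nonnegative terms and is at most $D$ at the origin. Therefore
\[
\phi(a)+\phi(b_p)\le D,\qquad\zeta\|b_p\|\le\sqrt{2D},\qquad\tau^8\|u_p\|\le2\sqrt{2D}.
\]
It follows that $\|u_p\|_K\le D+4\sqrt{2D}\le5D$.

Let $\psi(u)=\min_b\Psi(u,b)$. This function is convex, and it is smooth by the implicit function theorem. Optimality gives $\nabla\psi(u_p)+\sigma u_p=\tau^8p$. So the map $p\mapsto u_p$ is Lipschitz, with Jacobian $\tau^8\Lambda^{-1}$, where $\Lambda=\nabla^2\psi(u_p)+\sigma I$. Integrating by parts in $p$,
\[
\tau^8\,\E\tr(J\Lambda^{-1}J)=\E\ip{Ju_p}{Jp}\le10d\,\E\big[D\|p\|\big]=O(d^{5/2})\le\tau^{-1}.
\]
By Markov's inequality, $\tr(J\Lambda^{-1}J)\le\tau^{-10}$ with probability at least $1-\tau$. In that case $J^2\preceq\tau^{-10}\Lambda$. Moreover, $\psi\le\Psi(\cdot,b_p)$ with equality at $u_p$, so $\nabla^2\psi(u_p)\preceq\nabla^2f(a)$. This proves \eqref{eq:curv}.

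With probability at least $1-\tau$ we also have $\sqrt{2D}\le\tau^{-1}$, which gives the bounds on $u_p$ and $b_p$. Let $X=\ip{\nabla\phi(a+z)}y$, so that $X\le\phi(y)$. Optimality in $b$ gives $\nabla f(a)=-\nabla f(b_p)-\zeta^2b_p$. Hence $-\E X\le\phi(y)+\zeta^2\|b_p\|\|y\|$, and
\[
\E|X|=2\E\max\{X,0\}-\E X\le3\phi(y)+\sqrt{2D}\,\zeta\|y\|\le\tau^{-1}\big(\phi(y)+\zeta\|y\|\big).
\]
Applying this to both points in the definition of $\|y\|_K$ proves \eqref{eq:two}.
\end{proof}

Next we show that $\Pi$ acts as an approximate projection onto the long directions of $K$.

\begin{lemma}[Long directions]\label{lem:proj}
With probability $1-O(\tau)$, we have $\|\Pi e_i\|_K\le2\tau^3$ for all $i\le d$, and
\[
\|(I-\Pi)u\|\le\sigma^{-8}+\sigma^2R\qquad\text{for all }u\in K-K.
\]
\end{lemma}

\begin{proof}
Condition on the event of Lemma~\ref{lem:point} and on $\|\hat a-a\|\le\zeta$. The laws of $\hat a+z$ and $a+z$ are then within total variation distance $\zeta$. Let $g_i=\nabla\phi(\hat a+z_i)$. With probability $1-O(\tau)$, the following three statements hold.
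\begin{enumerate}
\item[(a)] $\|\hat g_i-g_i\|\le\zeta$ for all $i$. This follows from \eqref{eq:fd}, Markov's inequality and a union bound.
\item[(b)] The average of the matrices $g_ig_i^\top$ is within $\sigma^2$ of its mean in Frobenius norm. Indeed, the expected squared distance is at most $\sigma^5$.
\item[(c)] $\|J^{-1}g_i\|\le\sigma^{-6}$ for all $i$. Applying \eqref{eq:two} to the columns of $J^{-1}$ gives $\E\|J^{-1}\nabla\phi(a+z)\|\le d/\tau$. So (c) fails with probability at most $\sigma^{-5}(\sigma^6d/\tau+\zeta)\le\tau$.
\end{enumerate}

The final $W$ satisfies $\hat g_i^\top W^{-1}\hat g_i\le1$ for every $i$. For a selected index, this holds because $W\succeq\hat g_i\hat g_i^\top$. For any other index, it held when the index was scanned, by the matrix determinant lemma, and $W$ only grows.

Let $y$ be a column of $\Pi$. Since $0\preceq\Pi\preceq I$ and $\Pi W\Pi=\sigma^2\Pi$, we have $\|y\|\le1$ and $y^\top Wy\le\sigma^2$. By Cauchy--Schwarz, $|\ip{\hat g_i}y|\le\sigma$ for every $i$. Then (a) and (b) give
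\[
\E\ip{\nabla\phi(a+z)}y^2\le(\sigma+\zeta)^2+\sigma^2+\zeta\le4\sigma^2.
\]
By \eqref{eq:hess} and \eqref{eq:curv}, $\|y\|_K^2\le3\tau^{-10}\sigma=3\tau^6$. This proves the first claim.

Now let $u\in K-K$, so that $\|u\|\le2R$ and $\|u\|_K\le2(1+\zeta R)$. By (a) and (c),
\[
|\ip{\hat g_i}u|\le\sigma^{-6}\|Ju\|+\zeta\|u\|\le4\sqrt d\,\sigma^{-6}(1+\zeta R).
\]
Let $G$ have the $k$ selected vectors as its rows, so that $W=G^\top G+\sigma^2I$. Then $\|Gu\|\le\sigma^{-7}(1+\zeta R)$. Each eigenvalue $\lambda$ of $G^\top G$ satisfies $\lambda^2/(\lambda+\sigma^2)^2\le\lambda/\sigma^2$. Hence $\|(I-\Pi)u\|\le\|Gu\|/\sigma\le\sigma^{-8}+\sigma^2R$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dilate}]
Assume the event of Lemma~\ref{lem:proj} and that Step 3 reaches its stated accuracy.

\emph{Inner ball.} We have $\|q_i\|_K\le1+\zeta+2\tau\le2$, so $\min_b\Psi(q_i,b)\le4+2\sqrt d$. The minimizer therefore has norm $\tau^{-O(1)}$, and so do $b_i$ and $c$. It also follows that $\phi(b_i)+\phi(b_i+q_i)\le4d$.

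For $y\in\B$, the point $c_0+P_0y/2$ is within distance $1$ of $\sum_i(b_i+\frac{1+y_i}2q_i)$. Each summand lies on the segment from $b_i$ to $b_i+q_i$. By sublinearity, $\phi(c_0+P_0y/2)\le4d^2+1\le5d^2$. Dividing by $10d^2$ gives
\begin{equation}\label{eq:inner}
\phi(c+Py)\le1/2\qquad\text{for all }y\in\B.
\end{equation}
In particular, $\B\subseteq K'$ and $c\in K$.

\emph{Outer ball.} Each eigenvalue $\pi\in[0,1]$ of $\Pi$ satisfies $(1+\tau^{-2}\pi)^{-1}\le2\tau^2+2(1-\pi)$. So for $u\in K-c$,
\[
\|P^{-1}u\|\le20d^2\big(2\tau^2\|u\|+2\|(I-\Pi)u\|\big)\le20d^2\big(4\tau^2R+2\sigma^2R+2\sigma^{-8}\big)\le\tau R+\sigma^{-9}.
\]
The bounds on $\|P\|$ and $\|P^{-1}\|$ follow from $0\preceq\Pi\preceq I$.

\emph{The new evaluator.} Given $y$, compute $Py$ by Lemma~\ref{lem:det}. The gauge of $K'$ at $y$ is the root $t^*\in[0,\|y\|]$ of $h(t)=\phi(tc+Py)-t$. By \eqref{eq:inner} we have $\phi(c)\le1/2$, so $h(t')\le h(t)-(t'-t)/2$ for $t'\ge t$. If $h$ is computed with error $\eta$, its sign can therefore be wrong only within $2\eta$ of $t^*$. Bisection finds $t^*$ to within $2^{-B}$ in $O(B)$ steps. Since $\phi$ is $1$-Lipschitz and its arguments have norm at most $\tau^{-O(1)}\|y\|$, precision $B+O(\log(1/\tau))$ suffices. Once the record and the random vectors are fixed, this subroutine is deterministic.
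\end{proof}

\subsection{From dilations to optimization}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $F^*=\min_\B F$. The algorithm works in phases. A phase starts from a point $x_0\in\B$ with gap $\Delta=F(x_0)-F^*$ and returns a point with gap at most $\Delta/2+\eps/4$. Starting from the origin, $\log(2/\eps)$ phases suffice.

\emph{Rounding a sublevel set.} Choose an $O(\ell)$-bit number $\lambda$ with $\eps/4\le\lambda-F(x_0)\le\eps/3$. (Values can be stored modulo $8$, since they lie in an interval of length $2$.) Let $K=\{x\in\B:F(x)\le\lambda\}$. This set contains the ball of radius $\eps/8$ around $(1-\eps/8)x_0$. Translating and scaling turns it into a $(16/\eps)$-round body $K_0$. Membership in $K$ costs at most one query, so bisection gives an evaluator for $K_0$.

Apply Lemma~\ref{lem:dilate} successively $H=\lceil\log(16/\eps)/\log(1/\tau)\rceil$ times, keeping all the records. The last body $K_H$ is $R$-round with $R=3\sigma^{-9}$. We have $K=\Phi(K_H)$ for an affine map $\Phi$ with linear part $L=\frac\eps8P_1\cdots P_H$.

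Since $H\log(1/\tau)=O(\ell)$, all nested calls have precision $O(\ell)$, and $\|L\|,\|L^{-1}\|\le2^{O(\ell)}$. The matrices $P_j$ are symmetric, so we can apply both $\Phi$ and $L^\top$ at any precision $O(\ell)$.

\emph{Halving the gap.} Let $\Phi(y^*)$ be a minimizer of $F$, so that $\|y^*\|\le R$. By convexity, the set
\[
K^*=\{x\in\B:F(x)\le(\lambda+F^*)/2\}
\]
contains $\Phi(\frac12y^*+\frac12\B)$. Starting from $y=0$, perform $2R^2$ normalized subgradient steps, as follows.

Compute a point $x$ with $\|\Phi^{-1}(x)-y\|\le0.01$. If $x\notin\B$, let $g=x$. Otherwise query $x$ and let $g$ be the subgradient; if $g=0$, then $x$ is optimal and we stop. Let $\nu=L^\top g/\|L^\top g\|$, and replace $y$ by $y-\nu/2$, computed to within $1/(100R)$. For this, it suffices to store $g/\|g\|$ at precision $O(\ell)$.

If $x\notin K^*$, then $\ip g{x'-x}\le0$ for all $x'\in K^*$. Taking $x'=\Phi(\frac12y^*+\frac12\nu)$ gives $\ip\nu{y-y^*/2}\ge0.49$. So, until $K^*$ is reached, each step lowers $\|y-y^*/2\|^2$ by at least $1/5$. This quantity starts at no more than $R^2/4$, so some queried point lies in $K^*$.

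The phase returns the best queried point, comparing values after rounding them down to multiples of $\eps/16$. Its gap is at most $(\Delta+\eps/3)/2+\eps/16\le\Delta/2+\eps/4$. The records are then discarded.

\emph{Resources.} The records take $O(Hd\log^2(1/\tau))$ bits and the stack of nested calls takes $O(Hd\ell)$ bits. Both are $O(d\ell^2)$.

One call to any of the evaluators, or one application of $\Phi$ or $L^\top$, costs $(d\ell)^{O(H)}$ queries. The whole algorithm makes $\tau^{-O(1)}$ such top-level calls. Since $H=O(\sqrt{\ell/\log(d\ell)})$, the number of queries is
\[
\tau^{-O(1)}(d\ell)^{O(H)}=\exp\Big(O\big(\sqrt{\ell\log(d\ell)}\big)\Big).
\]
The second form of the bound follows from the AM--GM inequality.

There are $O(\ell^2)$ dilations in total, so the failure probability is $O(\ell^2\tau)\le1/3$. The algorithm aborts if it would exceed its memory or query budget, which can happen only after a failure.
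\end{proof}

\appendix
\section{Useful Lemmas}

\begin{lemma}[Projection of a random unit vector]\label{lem:sphere}
Let $d$ be sufficiently large, and let $v$ be uniform on the unit sphere of a space $E$ with $\dim E\ge d/4$. If $U\subseteq E$ is a subspace of dimension at most $t$, then
\[
\Pr\big[\|\proj_Uv\|>8\sqrt{t/d}\,\big]\le e^{-4t}.
\]
\end{lemma}

\begin{proof}
The function $\|\proj_Uv\|$ is $1$-Lipschitz and has mean at most $2\sqrt{t/d}$. By concentration on the sphere \cite{Led01}, it exceeds its mean by $h$ with probability at most $e^{-(\dim E-2)h^2/2}$. Take $h=6\sqrt{t/d}$.
\end{proof}

\begin{lemma}[Gaussian singular values, \cite{DS01}]\label{lem:sv}
Let $k\le k'$. With probability at least $1-2e^{-h^2/2}$, all $k$ singular values of a $k\times k'$ standard Gaussian matrix lie in $[\sqrt{k'}-\sqrt k-h,\ \sqrt{k'}+\sqrt k+h]$.
\end{lemma}

Faster versions of the next lemma appear in \cite{LNY25}. We include a short deterministic proof.

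\begin{lemma}[Linear algebra in linear space]\label{lem:det}
Let $B\ge\log d$, and let $W$ be a $d\times d$ integer matrix whose $B$-bit entries are supplied by a subroutine. With $\poly(d,B)$ calls and $O(dB)$ bits of memory, one can compute $\det W$ exactly. If $W$ is invertible, one can also compute $W^{-1}y$ to within $2^{-B}$ for any $B$-bit integer vector $y$.
\end{lemma}

\begin{proof}
Fix a prime $q>d$. By applying $W$ repeatedly to each basis vector, compute $\tr W^j\bmod q$ for all $j\le d$. This takes $O(d^4)$ calls and $O(d\log q)$ bits. Newton's identities then give $\det W\bmod q$.

Do this for consecutive primes above $d$, until their product exceeds $2\cdot d!\cdot2^{dB}$. These primes are at most $\poly(d,B)$, and the residues take $O(dB)$ bits in total. The Chinese remainder theorem recovers $\det W$.

By Cramer's rule, each coordinate of $W^{-1}y$ is a ratio of two such determinants. Compute and round the coordinates one at a time.
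\end{proof}

\end{document}
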